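# Abelian difference sets of every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many new parameter families of abelian difference sets whose order is a power of a prime dividing $v$. As a consequence, the densities $k/v$ of abelian difference sets are dense in $[0,1]$. The construction combines $\{0,1\}$-valued functions having a flat Fourier spectrum with an exact tiling theorem for finite projective spaces. It also gives strongly regular graphs, and difference sets of order $4^j$ without the character divisibility property.

## 1. Introduction

A $(v,k,\lambda)$ *difference set* is a $k$-subset $D$ of a group of order $v$ such that every nonidentity element equals $d_1d_2^{-1}$ for exactly $\lambda$ pairs $(d_1,d_2)\in D^2$. Its *order* is $n=k-\lambda$ and its *density* is $k/v$. The basic problem is to determine which parameters occur.

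### Previous results

From 1997 until 2026, all known difference sets with $\gcd(v,n)>1$ belonged, up to complementation, to five parameter families. These are due to Menon [14], McFarland [13], Spence [17], Davis and Jedwab [7], and Chen [5]; see the survey [11]. Up to complementation, the densities in these five families, and in the Singer, Paley–Hadamard and cyclotomic families, accumulate only at points of
$$\mathcal C=\{0\}\cup\Big\{\frac1q,\ \frac{q-1}{2q}\ :\ q\text{ a prime power}\Big\}.$$

The first new parameter family since 1997 appeared in December 2026 [1]. It combines McFarland difference sets with relative difference sets. Related constructions from McFarland, Spence and Menon difference sets are given in [2]. These examples disprove the multiplier conjecture, so their orders have a prime factor that does not divide $v$.

To my knowledge, the following two questions have remained open.

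1. When $n$ is a power of a prime dividing $v$, do any parameters occur outside the five families?
2. Which real numbers are limits of densities of difference sets?

I know of no earlier result showing that the densities are dense in any interval, even for symmetric designs. This paper answers both questions.

### New results

**Theorem 1.** Let $p$ be a prime, and let $a,b$ be positive integers with $a+b=U=p^e$ and $p\mid a+1$. If $p\ge5$, assume also that every base-$p$ digit of $a$ is $0$ or $p-1$. Let $\theta=p^j$ satisfy
$$\theta\equiv1\pmod a,\qquad \theta\equiv-1\pmod b, \tag{1}$$
and put
$$t=\frac{\theta-1}{a}+\frac{\theta+1}{b}.$$
If $\theta$ is sufficiently large in terms of $U$, then for every group $K$ of order $t$ the group $K\times\mathbb Z_p^{\,j+e}$ contains a difference set with
$$v=t\theta U,\qquad k=\theta(ta+1),\qquad \lambda=\frac{a\,\theta(\theta+1)}{b},\qquad n=\theta^2. \tag{2}$$

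Condition (1) says exactly that $t$ is an integer. For $p=2$, the theorem therefore shows that integrality is asymptotically sufficient for every pair of odd numbers with sum $2^e$.

If (1) has one solution $\theta$, it has infinitely many, and $k/v\to a/U$ along them. So for large $\theta$ the parameters lie outside the five families whenever $\min(a,b)/U\notin\mathcal C$. Here are some such families, with $i$ large.

| $(a,b)$ | $\theta$ | limiting density |
|---|---|---|
| $(q-1,\ q^2-q+1)$, for any prime power $q\ge3$ | $q^{6i+3}$ | $(q-1)/q^2$ |
| $(11,5)$ | $2^{20i+10}$ | $11/16$ |

**Theorem 2.** Every number in $[0,1]$ is a limit of densities of abelian difference sets whose orders are powers of $9$ tending to infinity.

It follows that symmetric designs have every limiting density. An abelian difference set gives an equiangular tight frame of $v$ vectors in $\mathbb C^k$ [20], so these frames also have every limiting ratio $k/v$.

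An abelian difference set has the *character divisibility property* if $\sqrt n$ divides $\chi(D)$ for every nontrivial character $\chi$. Jungnickel and Schmidt [11] asked for examples with $\gcd(v,n)>1$ that lack this property; see also [8]. In view of the recent papers [1, 2, 16], I claim no priority for the question as originally posed. Our method answers it under the extra requirement that $n$ be a prime power.

**Theorem 3.** There are infinitely many abelian difference sets with $v$ even and $n$ a power of $4$ that do not have the character divisibility property.

The threshold for $\theta$ in Theorem 1 is effective but very large. The proof does not give small examples.

### Method

We work with parallel classes, as in the construction of graphs with three eigenvalues by Greaves and Yip [9], which builds on Wallis [18] and Muzychuk [15]. They split the nullspace of a partial structure into orthogonal pieces indexed by parallel classes. They then fill it exactly with centred $\{0,1\}$-vectors, formed by selecting a union of lines in each of several copies of an affine plane.

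We use a recursive selection to obtain $\{0,1\}$-vectors of many different densities. Each occupies a complicated configuration of parallel classes, so covering every class exactly once becomes a tiling problem. Its solution is the main technical step.

The final assembly is that of McFarland [13] and of the covering extended building sets of Davis and Jedwab [7]. The tiling proof uses cyclotomy in the manner of Wilson [19], absorbers as in graph decomposition [3], and product grids in the spirit of [10].

## 2. Flat functions

All vector spaces are finite and over $\mathbb F_p$. We write $\mathbb P(V)$ for the set of one-dimensional subspaces, or *points*, of $V$. They correspond to the parallel classes of hyperplanes in the dual space $V^*$. With $\zeta$ a primitive complex $p$th root of unity, every function on $V^*$ has a unique expansion
$$f(w)=\sum_{y\in V}\hat f(y)\,\zeta^{w(y)}.$$

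Call $f:E^*\to\{0,1\}$ **flat of type $(c,e)$** if
$$\hat f(0)=c/p^e\qquad\text{and}\qquad |\hat f(y)|\in\{0,p^{-e}\}\quad\text{for all }y\ne0.$$
For $\mu\in\mathbb F_p^\times$, the numbers $\hat f(y)$ and $\hat f(\mu y)$ are Galois conjugate. So the **spectrum**
$$S(f)=\{\langle y\rangle\in\mathbb P(E):\hat f(y)\neq0\}$$
is well defined. Parseval's identity gives
$$(p-1)\,|S(f)|=c\,(p^e-c). \tag{3}$$
If $\varphi:E\to V$ is linear and injective, then $w\mapsto f(w\circ\varphi)$ is a flat function on $V^*$ of the same type, with spectrum $\varphi(S(f))$.

**Lemma 4.** Let $\varepsilon\in\{0,1,-1\}$. For $i\in\mathbb F_p$, let $f_i$ be a flat function on $E_i^*$, of type $(c,e-1)$ if $i\ne0$ and of type $(c+\varepsilon,e-1)$ if $i=0$. Put $E=\langle z\rangle\oplus\bigoplus_iE_i$ and define
$$f(w)=f_i(w|_{E_i}),\qquad\text{where } i=w(z).$$
Then $f$ is flat of type $(pc+\varepsilon,e)$. Its spectrum consists of the points $\langle y+\mu z\rangle$ with $\langle y\rangle\in\bigcup_iS(f_i)$ and $\mu\in\mathbb F_p$, together with $\langle z\rangle$ if $\varepsilon\ne0$.

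*Proof.* The indicator of $w(z)=i$ is $p^{-1}\sum_\mu\zeta^{\mu(w(z)-i)}$. Hence
$$\hat f(y+\mu z)=p^{-1}\zeta^{-\mu i}\hat f_i(y)\quad(0\neq y\in E_i),\qquad 
\hat f(\mu z)=p^{-e}\Big(\varepsilon+c\sum_i\zeta^{-\mu i}\Big),$$
and all other coefficients vanish. ∎

We call $z$ the *root* of $f$.

**Corollary 5.** Let $0\le c<p^e$. If $p\le3$, or if all base-$p$ digits of $c$ lie in $\{0,p-1\}$, then flat functions of types $(c,e)$ and $(c+1,e)$ exist.

*Proof.* For $e=0$, use the constants $0$ and $1$. Otherwise write $c=pc'+\delta$ with $0\le\delta<p$. By induction, types $(c',e-1)$ and $(c'+1,e-1)$ exist. Lemma 4 then gives type $(pc'+\delta',e)$ for each $\delta'\in\{0,1,p-1,p\}$. This set contains $\delta$ and $\delta+1$. ∎

## 3. A tiling theorem

In this section $\Sigma\subseteq\mathbb P(E)$ is any set of $N$ points with $p\nmid N$. We fix one vector on each point, and also regard $\Sigma$ as this set of vectors. A **tile** in $V$ is a set $\varphi(\Sigma)\subseteq\mathbb P(V)$, where $\varphi:E\to V$ is linear and injective. A set of points is *tiled* if it is partitioned into tiles.

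In the free abelian group on $\mathbb P(V)$, write $[u]$ for the generator $\langle u\rangle$ and $[\Omega]$ for the sum of the points of a set $\Omega$. Let $L(V)$ be the subgroup generated by the elements
$$[\varphi]=\sum_{x\in\Sigma}[\varphi(x)],$$
where $\varphi:E\to V$ is linear and nonzero on every $x\in\Sigma$. Here $\varphi$ need not be injective.

**Theorem 6.** Let $\dim V_0\ge\dim E$, and let $\Omega\subseteq\mathbb P(V_0)$ satisfy $[\Omega]\in L(V_0)$. Then
$$\Omega\cup\big(\mathbb P(V)\setminus\mathbb P(V_0)\big)$$
can be tiled for every sufficiently large space $V\supseteq V_0$ with $|V|\equiv|V_0|\pmod{(p-1)N}$.

The proof uses three lemmas. The first turns the signed identity for $[\Omega]$ into two genuine tilings.

**Lemma 7.** If $[\Omega]\in L(V_0)$, then there are a space $X\supseteq V_0$ and a set $Z\subseteq\mathbb P(X)\setminus\mathbb P(V_0)$ such that both $Z$ and $Z\cup\Omega$ can be tiled.

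*Proof.* Write $[\Omega]=\sum_i\varepsilon_i[\varphi_i]$ with $\varepsilon_i=\pm1$. Fix $x_0\in\Sigma$ and a decomposition $E=\langle x_0\rangle\oplus E'$, and write $x=\kappa(x)x_0+x'$ with $x'\in E'$. Put $\Sigma'=\Sigma\setminus\{x_0\}$, so that $x'\ne0$ for $x\in\Sigma'$.

*First grids.* For each $i$, adjoin to $V_0$ a new direct summand $E\otimes E'$ and define the bilinear map
$$B_i(x,y)=\kappa(y)\varphi_i(x)+x\otimes y'.$$
Let $Z_i$ consist of the points $\langle B_i(x,y)\rangle$ with $x\in\Sigma$ and $y\in\Sigma'$. They lie outside $V_0$.

These points are distinct. Indeed, suppose $B_i(x,y)=\mu B_i(\tilde x,\tilde y)$. The tensor component gives $x=\tilde x$ and $y'=\mu\tilde y'$. The component in $V_0$ then gives $\kappa(y)=\mu\kappa(\tilde y)$, and so $y=\tilde y$.

For $y\in\Sigma'$, the map $B_i(\cdot,y)$ is injective. We call its tile a *row*; the rows partition $Z_i$. For $x\in\Sigma$, the map $B_i(x,\cdot)$ is injective because $\varphi_i(x)\neq0$. We call its tile a *column*. It contains exactly one point of $V_0$, namely $\langle\varphi_i(x)\rangle$. With these points removed, the columns also partition $Z_i$.

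Give the rows and columns of $B_i$ the sign $\varepsilon_i$. At each point of $V_0$, the number of positive columns minus the number of negative columns is $1$ on $\Omega$ and $0$ elsewhere. Pair every negative column with its own positive column through the same point of $V_0$. One positive column remains unpaired at each point of $\Omega$, and none remains elsewhere.

*Second grids.* Consider one pair. Let $S$ and $T$ be the linear maps defining its positive and negative columns, rescaled so that $S(x_0)=T(x_0)=u$. They come from different indices $i$, so $S(E)\cap T(E)=\langle u\rangle$. Adjoin a new summand $E'\otimes E'$ and put
$$C(x,y)=\kappa(x)\kappa(y)u+\kappa(y)S(x')+\kappa(x)T(y')+x'\otimes y'.$$
This induces an injective linear map on $E\otimes E$, with $C(x,x_0)=S(x)$ and $C(x_0,y)=T(y)$. Let $Z_C$ consist of the points $\langle C(x,y)\rangle$ with $x,y\in\Sigma'$. Then:

- the tiles $C(x,\Sigma)$, for $x\in\Sigma'$, partition $Z_C\cup(S(\Sigma)\setminus\{\langle u\rangle\})$;
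- the tiles $C(\Sigma,y)$, for $y\in\Sigma'$, partition $Z_C\cup(T(\Sigma)\setminus\{\langle u\rangle\})$.

Do this for every pair, and let $Z$ be the union of all the sets $Z_i$ and $Z_C$. These sets are pairwise disjoint, as their components in the new summands show.

The positive rows and the tiles $C(\Sigma,y)$ partition $Z$. The negative rows, the tiles $C(x,\Sigma)$ and the unpaired columns partition $Z\cup\Omega$. ∎

We next use Weil's bound [12, Theorem 5.41]. If $\psi$ is a multiplicative character of $\mathbb F_Q$ of order $m>1$, and the monic polynomial $F$ is not an $m$th power and has $h$ distinct roots, then $|\sum_\xi\psi(F(\xi))|\le(h-1)\sqrt Q$.

**Lemma 8.** Let $q$ be a power of $p$, and let $Y$ be a vector space. Let $\eta:Y\setminus\{0\}\to\mathbb F_q^\times$ be *homogeneous*, meaning that $\eta(\mu y)=\mu\eta(y)$ for $\mu\in\mathbb F_p^\times$. For every sufficiently large $r\equiv1\pmod{p-1}$, there is an injective $\mathbb F_p$-linear map $g:Y\to\mathbb F_{q^r}$ with
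$$\operatorname{Nm}(g(y))=\eta(y)\qquad(y\ne0),$$
where $\operatorname{Nm}$ is the norm to $\mathbb F_q$.

*Proof.* Put $Q=q^r$. Let $y_1,\dots,y_h$ represent the points of $Y$, and choose an injective linear map $\iota:Y\to\mathbb F_Q$. The elements $\beta_i=\iota(y_i)^{p-1}$ are distinct. For $\xi\in\mathbb F_Q$, the map $g(y)=\xi\,\iota(y)+\iota(y)^p$ is linear, and $g(y_i)=\iota(y_i)(\xi+\beta_i)$. We need
$$\operatorname{Nm}(\xi+\beta_i)=\eta(y_i)/\operatorname{Nm}(\iota(y_i))\qquad(1\le i\le h).$$

Count the solutions $\xi\notin\{-\beta_1,\dots,-\beta_h\}$ using the characters of $\mathbb F_q^\times$. The trivial characters contribute $(Q-h)/(q-1)^h$. Every other term is a multiple of a sum
$$\sum_\xi\psi\Big(\prod_i(\xi+\beta_i)^{k_i}\Big),$$
where $\psi$ has order $q-1$ and the exponents $0\le k_i\le q-2$ are not all zero. By Weil's bound, these terms contribute $O(h\sqrt Q)$ in total. So a solution exists for large $r$.

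For $\mu\in\mathbb F_p^\times$ we have $\operatorname{Nm}(\mu)=\mu^r=\mu$. Hence $\operatorname{Nm}(g(y))=\eta(y)$ for all $y\neq0$. In particular, $g$ is injective. ∎

**Lemma 9.** Suppose that $V_0=0$ or $\dim V_0\ge\dim E$. Let $\mathcal P$ be a family of disjoint tiles in $V_0\oplus Y_0$ that contain no point of $V_0$. Let $q>1$ be a power of $p$ with
$$q\equiv1\pmod{(p-1)N},\qquad q\ge|Y_0|,\qquad q>(p-1)N|\mathcal P|.$$
For every sufficiently large $r\equiv1\pmod{p-1}$, there is a linear embedding $V_0\oplus Y_0\to V=V_0\oplus\mathbb F_{q^r}$, equal to the identity on $V_0$, under which $\mathcal P$ extends to a tiling of $\mathbb P(V)\setminus\mathbb P(V_0)$.

*Proof.* Add tiles lying in new direct summands, each a copy of $E$, until there are exactly $(q-1)/((p-1)N)$ tiles. Let $\varphi_{i,0}$ be their defining maps, and let $\alpha_i:E\to V_0$ be the $V_0$-component of $\varphi_{i,0}$.

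If $V_0\ne0$, identify $V_0$ with a field and fix an injective linear map $\iota:E\to V_0$. For each $i$ and each nonzero $\gamma\in V_0$, adjoin another copy of $E$ and define
$$\varphi_{i,\gamma}(x)=\big(\alpha_i(x)+\gamma\,\iota(x),\ x\big),$$
with the second component in that copy. Let $Y$ be the sum of $Y_0$ and all the new summands. The tiles $\varphi_{i,\gamma}(\Sigma)$, for $\gamma\in V_0$, are pairwise disjoint in $V_0\oplus Y$ and contain no point of $V_0$.

For $u\in V_0$, let $R_u$ be the set of $y\in Y\setminus\{0\}$ such that $\langle(u,y)\rangle$ lies in one of these tiles. For each $i$ and each of the $(p-1)N$ nonzero multiples $x$ of vectors in $\Sigma$, exactly one $\gamma$ gives $\varphi_{i,\gamma}(x)$ the first component $u$. Hence $|R_u|=q-1$. Moreover $R_{\mu u}=\mu R_u$ for $\mu\in\mathbb F_p^\times$, and a vector outside $Y_0$ lies in at most one $R_u$.

We construct a homogeneous map $\eta:Y\setminus\{0\}\to\mathbb F_q^\times$ that is bijective on every $R_u$.

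- On $Y_0$, use any injective linear map into $\mathbb F_q$.
- For one vector $u$ on each point of $V_0$, extend $\eta$ from $R_u\cap Y_0$ to a bijection $R_u\to\mathbb F_q^\times$. Define $\eta$ on each $R_{\mu u}$ by homogeneity.
- The set $R_0$ is a union of $\mathbb F_p^\times$-orbits. Extend $\eta$ to a bijection on $R_0$ orbit by orbit.
- On all remaining orbits, choose any homogeneous values.

These choices do not conflict, because the sets $R_u\setminus Y_0$ are pairwise disjoint.

Take $g$ from Lemma 8, and let $H\le\mathbb F_{q^r}^\times$ be the kernel of the norm. Apply each injective linear map $(u,y)\mapsto(u,h\,g(y))$, with $h\in H$, to each tile $\varphi_{i,\gamma}(\Sigma)$. Given $(u,\xi)\in V$ with $\xi\ne0$, there is a unique $y\in R_u$ with $\eta(y)=\operatorname{Nm}(\xi)$, and then a unique $h\in H$ with $h\,g(y)=\xi$. So the resulting tiles partition $\mathbb P(V)\setminus\mathbb P(V_0)$. The case $h=1$ gives the required embedding. ∎

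*Proof of Theorem 6.* Let $s$ be the multiplicative order of $p$ modulo $(p-1)N$. Apply Lemma 9 with both initial spaces zero, with $\mathcal P=\varnothing$ and with $q=p^s$. For a large $r\equiv1\pmod{p-1}$, it shows that all points of a space of dimension $d_1=sr$ or $d_2=s(r+p-1)$ can be tiled. Note that $\gcd(d_1,d_2)=s$.

Now take $Z$ from Lemma 7, and apply Lemma 9 to a tiling $\mathcal P$ of $Z$. In the resulting tiling, replace $\mathcal P$ by a tiling of $Z\cup\Omega$. This proves the assertion for one space $V$ with $\dim V\ge d_2$ and $\dim V\equiv\dim V_0\pmod s$.

Finally, suppose the assertion holds for some $V$ with $\dim V\ge d_2$, and let $\dim Y\in\{d_1,d_2\}$. Identify $V$ with a field, and choose an injective linear map $\iota:Y\to V$. As in [4], the subspaces
$$\{(\gamma\,\iota(y),y):y\in Y\}\qquad(\gamma\in V)$$
partition the points of $V\oplus Y$ outside $V$. Each can be tiled, so the assertion holds for $V\oplus Y$. Every large multiple of $s$ is a nonnegative integer combination of $d_1$ and $d_2$, which completes the proof. ∎

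## 4. The integral condition

Fix $p,e,a,b$ as in Theorem 1, and assume that (1) has a solution. The integers $a$ and $b$ are coprime to each other and to $p$.

Put $c=(a+1)/p$. Corollary 5, applied to $c-1=\lfloor a/p\rfloor$, gives flat functions $f_0$ of type $(c-1,e-1)$ and $f_1$ of type $(c,e-1)$. Use Lemma 4 to form:

- $f$ on $E^*$, of type $(a,e)$, from $f_0$ and $p-1$ copies $f_1,\dots,f_{p-1}$ of $f_1$;
- $f^+$ on $(E^+)^*$, of type $(a+1,e)$, from $p$ copies of $f_1$.

Let $\Sigma=S(f)$ and $\Sigma^+=S(f^+)$, of sizes $N$ and $N^+$. From now on, tiles are copies of this $\Sigma$. By (3),
$$(p-1)N=ab,\qquad (p-1)N^+=(a+1)(b-1),$$
so $p\nmid N$. For every $\theta$ satisfying (1) we have $tab=\theta U+a-b$, and therefore
$$\frac{\theta U-1}{p-1}=(t-1)N+N^+. \tag{4}$$
Write $\nu_p$ for the $p$-adic valuation, with $\nu_p(0)=\infty$.

**Lemma 10.** We have $\nu_p\big((a+1)(b-1)\big)\ge\nu_p(ab+1)$.

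*Proof.* This is trivial if $b=1$. Otherwise put $h=\nu_p(a+1)$, so that $1\le h<e$. Since $b-1=U-(a+1)$, the left side equals $2h$. Also
$$ab+1=aU-(a-1)(a+1).$$
For odd $p$ this has valuation $h$, as required.

Let $p=2$. If $h=e-1$, then $a=U/2-1$ and $ab+1=(a+1)(b-1)$. If $2\le h\le e-2$, then $\nu_2(ab+1)=h+1\le2h$.

In the remaining case $h=1$ and $e\ge3$, so $b\equiv3\pmod4$ and $b\equiv-a\pmod 8$. Taking Jacobi symbols in (1) gives
$$1=\Big(\frac2a\Big)^j=\Big(\frac2b\Big)^j=\Big(\frac{-1}b\Big)=-1.$$
So this case does not occur. ∎

**Proposition 11.** Let $\theta_0$ be a sufficiently large power of $p$ satisfying (1), and let $V_0\supseteq E^+$ have size $\theta_0U$. Then $[\mathbb P(V_0)\setminus\Sigma^+]\in L(V_0)$.

*Proof.* Write $L=L(V_0)$, $\mathbf 1=[\mathbb P(V_0)]$, $N_0=|\mathbb P(V_0)|$ and $d=\dim E$. We show that, modulo $L$, the element $\mathbf 1-[\Sigma^+]$ is killed both by a power of $p$ and by an integer prime to $p$.

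*A power of $p$.* Let $u,u'\in V_0$ be linearly independent, and fix $x_0\in\Sigma$. Choose an injective linear map $\varphi:E\to V_0$ with $\varphi(x_0)=u$ and $u'-u\notin\varphi(E)$. For $w\in E^*$, put $\varphi_w(x)=\varphi(x)+w(x)(u'-u)$. If $x\in\Sigma\setminus\{x_0\}$, then $w(x)$ is equidistributed when $w(x_0)$ is fixed. Hence
$$\sum_{w(x_0)=0}[\varphi_w]-\sum_{w(x_0)=1}[\varphi_w]=p^{d-1}\big([u]-[u']\big).$$
So $L$ contains $p^{d-1}$ times every element with coefficient sum zero. By (4), the coefficient sum of $\mathbf 1-[\Sigma^+]$ is a multiple of $N$. Subtracting a multiple of one tile shows that $p^{d-1}(\mathbf 1-[\Sigma^+])\in L$.

*An integer prime to $p$.* Work in
$$A=\big(\mathbb Z^{\mathbb P(V_0)}/L\big)\otimes\mathbb Z_{(p)},$$
where integers prime to $p$ are invertible. It suffices to show that $\mathbf 1=[\Sigma^+]=0$ in $A$.

Identify $V_0$ with a field. The group $V_0^\times/\mathbb F_p^\times$ acts regularly on the points. Summing the images of one tile under this group gives $N\mathbf 1\in L$. Hence $\mathbf 1=0$ in $A$.

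Let $z\in E^+$ be the root of $f^+$, and put $\overline V=V_0/\langle z\rangle$. This space has $N_1=(N_0-1)/p$ points, and $N_1\equiv1\pmod p$. Each point of $\overline V$ has $p$ preimages in $\mathbb P(V_0)\setminus\{\langle z\rangle\}$.

Write $E_i$ for the summand of $E$ belonging to $f_i$. For an injective linear map $\psi:E_i\to\overline V$, let $C_i(\psi)$ be the sum of all preimages of the points of $\psi(S(f_i))$. Given such maps $\psi_0,\dots,\psi_{p-1}$, lift them to $V_0$ and send the root of $f$ to $z$. By Lemma 4, this gives
$$[z]+\sum_iC_i(\psi_i)\in L. \tag{5}$$

We may vary one $\psi_i$ in (5) while fixing the others. So the class $C_i$ of $C_i(\psi)$ in $A$ does not depend on $\psi$. Identify $\overline V$ with a field and sum over the $N_1$ maps $\gamma\psi$, with $\gamma\in\overline V^\times/\mathbb F_p^\times$. This gives
$$N_1C_i=|S(f_i)|\,\big(\mathbf 1-[z]\big)=-|S(f_i)|\,[z].$$

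We have $\sum_i|S(f_i)|=(N-1)/p$. Multiplying (5) by $N_1$ therefore gives
$$\frac{N_0-N}{p}\,[z]=0.$$
On the other hand, $[\Sigma^+]=pC_1$ in $A$, and $N^+=p^2|S(f_1)|$. Hence
$$N_1[\Sigma^+]=-\frac{N^+}{p}\,[z].$$
Finally, $(p-1)(N_0-N)=\theta_0U-(ab+1)$. For large $\theta_0$, Lemma 10 gives
$$\nu_p(N_0-N)=\nu_p(ab+1)\le\nu_p(N^+).$$
Thus $[\Sigma^+]=0$ in $A$. ∎

## 5. Proof of Theorem 1

Fix $V_0$ as in Proposition 11. Let $\theta$ be large and satisfy (1), and let $V\supseteq V_0$ have size $\theta U$. Then $|V|\equiv|V_0|\pmod{ab}$. By Theorem 6 and (4), $\mathbb P(V)$ is the disjoint union of $\Sigma^+$ and $t-1$ tiles.

We therefore have $t$ flat functions on $V^*$ whose spectra partition $\mathbb P(V)$. Label them $F_g$, for $g\in K$, in any way. The type of $F_g$ is $(a_g,e)$, where one $a_g$ equals $a+1$ and all the others equal $a$. Put
$$D=\{(g,w)\in K\times V^*:F_g(w)=1\}.$$
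Then $|D|=\theta(ta+1)$.

The number of representations of a nonidentity element $(h,w)$ as $d_1d_2^{-1}$ is
$$\sum_{g\in K}\sum_{w'\in V^*}F_{hg}(w'+w)F_g(w')
=\theta U\sum_{g\in K}\sum_{y\in V}\hat F_{hg}(y)\,\overline{\hat F_g(y)}\,\zeta^{w(y)}.$$

If $h\ne1$, the spectra of $F_{hg}$ and $F_g$ are disjoint. Only $y=0$ contributes, and the total is $(\theta/U)(ta^2+2a)$.

If $h=1$, then $w\ne0$. The terms with $y=0$ contribute $(\theta/U)(ta^2+2a+1)$. Every point lies in exactly one spectrum, so the other terms contribute
$$\frac\theta U\sum_{y\ne0}\zeta^{w(y)}=-\frac\theta U.$$

In both cases the total is $\lambda=\theta a(ta+2)/U$. Since $ta+2=(\theta+1)U/b$, this gives the parameters (2). ∎

The same tiling can be used in Wallis's construction [18].

**Corollary 12.** In Theorem 1, suppose that $p=2$ and $b>1$. For large $\theta$ there is a strongly regular graph with parameters $(v,k,\lambda,\lambda)$ given by (2).

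*Proof.* Since $b>1$, we may translate $f^+$ so that $f^+(0)=0$. For each $g\in K$, list the maps defining the $t-1$ tiles as $\varphi_{gh}$, with $h\ne g$, and let $\varphi_{gg}$ be the inclusion of $E^+$. On the vertex set $K\times V^*$, join $(g,w)$ to $(h,w')$ when
$$f(w\circ\varphi_{gh}+w'\circ\varphi_{hg})=1,$$
using $f^+$ in place of $f$ if $g=h$. This relation is symmetric and has no loops.

The adjacency matrix $A$ sends the character $\varphi_{hg}(x)$ of copy $h$ to $\pm\theta$ times the character $\varphi_{gh}(x)$ of copy $g$, and sends it back with the same sign. As $x$ runs through the relevant spectra, this accounts for every nontrivial character of every copy exactly once. On functions constant on each copy, $A$ acts as $\theta(aJ_t+I_t)$. Hence $A^2=\theta^2I+\lambda J$. ∎

## 6. Proof of Theorem 2

Fix $0<\alpha<\beta<1$. It suffices to find $U=3^e$ and $b\in(\alpha U,\beta U)$ such that $a=U-b\equiv2\pmod3$ and (1) has a solution $\theta=3^j$. Theorem 1 with $K$ cyclic then gives abelian difference sets whose densities tend to $1-b/U$.

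Let $M=2^s$ be large. If the least positive residue of $3^e$ modulo $M$ is below $M/3$, then that of $3^{e+1}$ is three times as large. So we can choose $e$ with
$$M^{1/3}\le e\le M^{1/3}+s+1$$
for which this residue exceeds $M/3$. Put $U=3^e$. Then $\log U\asymp M^{1/3}$, and the least positive residue $\rho$ of $U-2$ modulo $M$ is at least $M/4$.

Consider the primes $\ell$ with
$$\alpha U<2\ell<\beta U,\qquad \ell\equiv1\pmod M,\qquad \ell\equiv2\pmod 3.$$
The Siegel–Walfisz theorem [6, §22] says that a reduced residue class modulo $Q$ contains $(1+o(1))\,x/(\phi(Q)\log x)$ primes up to $x$, uniformly for $Q\le(\log x)^4$. Taking $Q=3M$, we find $\gg U/(M\log U)$ such primes $\ell$.

For each of them put $b=2\ell$ and $a=U-2\ell$. Then $a$ is odd, $a\equiv2\pmod3$ and $a\equiv\rho\pmod M$.

Call $a$ *bad* if it has a prime factor congruent to $1$ modulo $M$. In that case $a=m(1+iM)$ with $i\ge1$ and $m\equiv\rho\pmod M$. So the number of bad values is at most
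$$\sum_{\substack{m\le U\\ m\equiv\rho\ (\mathrm{mod}\ M)}}\frac{U}{mM}
\le\frac UM\Big(\frac1\rho+\frac{1+\log U}{M}\Big)\ll\frac{U\log U}{M^2}.$$
Since $(\log U)^2/M\to0$, some prime $\ell$ gives a value of $a$ that is not bad. Fix it.

Let $o_a$ and $o_\ell$ be the multiplicative orders of $3$ modulo $a$ and $\ell$. Since $a$ is odd and not bad, $M\nmid o_a$. By quadratic reciprocity, $3$ is a nonresidue modulo $\ell$. Thus $\nu_2(o_\ell)=\nu_2(\ell-1)$, and so $M\mid o_\ell$.

It follows that $j=\tfrac12\operatorname{lcm}(o_a,o_\ell)$ is a multiple of $o_a$ and an odd multiple of $o_\ell/2$. Hence $3^j\equiv1\pmod a$ and $3^j\equiv-1\pmod{2\ell}$, which is (1). ∎

## 7. Proof of Theorem 3

Take $p=2$, $(a,b)=(7,9)$ and $\theta=2^{42m-3}$ with $m$ large. Since $2^{42}\equiv1\pmod{441}$, condition (1) holds and $7$ divides $t=2(8\theta-1)/63$. Let $K$ be cyclic of order $t$, and let $g\in K$ have order $7$.

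In Section 4, build $f_1$ of type $(4,3)$ by applying Lemma 4 twice with $\varepsilon=0$, starting from a coordinate function, which has type $(1,1)$. Let $z,z',z''$ be the successive roots of $f$ along the branch on which all three take the value $1$. Let $y$ be the coordinate at the end of this branch.

Put $P=\langle z,z',z''\rangle$ and write $E=P\oplus\langle y\rangle\oplus R$, where $R$ is the sum of the remaining summands. Let $\pi\in P^*$ take the value $1$ on $z,z',z''$. Then
$$f(w)=f^\circ(w)-\tfrac12\,\mathbf 1_{\{w|_P=\pi\}}\,(-1)^{w(y)}, \tag{6}$$
where $f^\circ$ depends only on $w|_{P\oplus R}$ and equals $\frac12$ when $w|_P=\pi$. By Lemma 4, $\Sigma$ consists of $z$, the coset $y+P$, and vectors with nonzero $R$-component.

We choose four embeddings $\varphi_1,\dots,\varphi_4$ of $E$ into $V_0$, with images in a complement of $E^+$, as follows.

- They map $P$ onto a common copy of $P$, preserve $\pi$, and send $z$ to the four different vectors on which $\pi=1$.
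- They send $y$ to $y_1,y_2,y_3$ and $y_4=y_1+y_2+y_3$, where $y_1,y_2,y_3$ are independent modulo $P$.
- They map $R$ onto four further independent summands.

The four tiles are disjoint from each other and from $\Sigma^+$. Removing them from $\mathbb P(V_0)\setminus\Sigma^+$ preserves membership in $L(V_0)$. By Theorem 6, the tiling in Section 5 can therefore be chosen to contain them. Give their functions the labels $1,g,g^2,g^4$.

The function
$$B(w)=\tfrac12\big((-1)^{w(y_1)}+(-1)^{w(y_2)}+(-1)^{w(y_3)}-(-1)^{w(y_4)}\big)$$
takes only the values $\pm1$. In the four copies of (6), replace the factor $(-1)^{w(y_i)}$ by $-B,B,B,B$, respectively. The four functions remain $\{0,1\}$-valued, so we obtain a new subset $D'$ of $K\times V^*$.

Index the characters of $K\times V^*$ by pairs $(\psi,x)$, where $\psi$ is a character of $K$ and $x\in V$. The character sums of $D'$ and $D$ agree unless $x\in\bigcup_i(y_i+P)$. For such $x$, the character sum of $D'$ is
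$$\pm\frac\theta2\big(-1+\psi(g)+\psi(g)^2+\psi(g)^4\big).$$
This equals $\pm\theta$ if $\psi(g)=1$, and $\pm\theta\,(-3\pm\sqrt{-7})/4$ otherwise.

Every nontrivial character sum of $D'$ thus has modulus $\theta$, and $|D'|=|D|$. By Fourier inversion, $D'$ is a difference set with the same parameters as $D$. However, $(-3\pm\sqrt{-7})/4$ has trace $-3/2$, so it is not an algebraic integer. Hence $D'$ lacks the character divisibility property. ∎
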